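# The isomorphism problem for finitely presented simple groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether two finite presentations of infinite simple groups define isomorphic groups. This remains true when one of the groups is fixed, and when all the groups are acyclic and of type $F_\infty$. In fact, every computably enumerable equivalence relation reduces to isomorphism of such groups. The groups are topological full groups of one-vertex 2-graphs. The main step is a rigidity theorem: for our 2-graphs, every groupoid isomorphism preserves periods exactly, and therefore yields a conjugacy of two-sided systems.

## 1. Introduction

### Previous results

Two of Dehn's three problems have long been settled for finitely presented simple groups. The word problem is solvable (Kuznetsov [Ku]), and the conjugacy problem can be unsolvable (Scott [Sc]). To our knowledge, the isomorphism problem for this class has remained open.

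For arbitrary finitely presented groups, isomorphism is undecidable (Adian and Rabin). Miller showed that every computably enumerable (c.e.) equivalence relation reduces to it [Mi]; see also [NS]. These proofs use groups with unsolvable word problem, which cannot embed in finitely presented simple groups.

Several standard sources of finitely presented simple groups have instead been classified by explicit invariants. They include the Higman–Thompson groups [Pa], the Brin–Higman–Thompson groups [DM], and the full groups of shifts of finite type and their products [MM, Ma2]. In a different direction, Salo proved that conjugacy is undecidable for reversible cellular automata and for elements of the Brin–Thompson groups $nV$, $n\ge2$ [Sa1, Sa2].

### New results

**Theorem A.** *Let $\approx$ be a c.e. equivalence relation on $\mathbb N$. There is a computable sequence of finite presentations of infinite simple groups $S_0,S_1,\dots$, all integrally acyclic and of type $F_\infty$, such that*
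$$S_m\cong S_n\iff m\approx n .$$

Taking $\approx$ to have an undecidable class gives the following.

**Corollary.** *There is a finitely presented simple group $S$ such that no algorithm decides whether a given finite presentation of a simple group defines a group isomorphic to $S$.*

Let $\sigma$ denote the shift, $(\sigma x)_j=x_{j+1}$. An *automorphism* of a full shift $B^{\mathbb Z}$, or reversible cellular automaton, is a homeomorphism $f$ commuting with $\sigma$. It has *radius* $R$ if $(fx)_j$ depends only on $x_{[j-R,j+R]}$. Every automorphism has some radius, and is specified by its local rule. Automorphisms $f,f'$ are *conjugate*, written $f\sim f'$, if $\theta f=f'\theta$ for a shift-commuting homeomorphism $\theta$.

For an integer $\rho\ge1$, let $\mathcal C_\rho$ be the class of automorphisms $f$ of full shifts such that:

* $f$ is a product of automorphisms of order at most two;
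* for some $R_0$ and all $n\in\mathbb Z$, the power $f^n$ has radius $\rho|n|+R_0$.

Theorem A follows at once from the next two theorems.

**Theorem B.** *From $\rho$ and $f\in\mathcal C_\rho$ one can compute a finite presentation of an infinite, simple, integrally acyclic group $S(f)$ of type $F_\infty$. For fixed $\rho$ and $f,f'\in\mathcal C_\rho$, we have $S(f)\cong S(f')$ if and only if $f\sim f'$.*

**Theorem C.** *For every c.e. equivalence relation $\approx$ there are $\rho$ and a computable sequence $f_n\in\mathcal C_\rho$ such that $f_m\sim f_n$ if and only if $m\approx n$.*

The starting point is the work of Carlsen and Rout [CR]. They identify isomorphisms of higher-rank graph groupoids with orbit equivalences that match up periodicity groups. They also show that isomorphisms preserving the degree cocycle give two-sided conjugacies. We build 2-graphs whose periodicity groups carry six recognisable directions. These directions force *every* groupoid isomorphism to preserve the degree cocycle up to a coboundary.

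Our proof also shows that isomorphism of the groupoids of aperiodic one-vertex 2-graphs with finitely many edges is undecidable. By [CR, §3], so are continuous orbit equivalence of these graphs and diagonal-preserving isomorphism of their $C^*$-algebras.

### Results used

All groupoids below are Hausdorff, second countable and étale, with Cantor unit space. We write $[[G]]$ for the topological full group.

* **(R1)** Minimal effective groupoids $G,G'$ are isomorphic if and only if $[[G]]\cong[[G']]$. If $G$ is also purely infinite, the commutator subgroup of $[[G]]$ is simple [Ma1, Theorems 3.10 and 4.16].
* **(R2)** Let $\Lambda$ be a one-vertex 2-graph with $n_1,n_2$ edges of the two colours, $2\le n_i<\infty$. The homology of its groupoid $G_\Lambda$ is that of the Koszul complex over $\mathbb Z$ of $(n_1-1,n_2-1)$. It therefore vanishes in all degrees if these integers are coprime [FKPS].
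* **(R3)** If $G$ is minimal and purely infinite and $H_*(G)=0$, then $[[G]]$ is integrally acyclic, and in particular perfect [Li1, Corollary D].
* **(R4)** For $\Lambda$ as in (R2), the group $[[G_\Lambda]]$ has type $F_\infty$ [Li2, Corollary D].
* **(R5)** Let $S$ act cellularly on a connected, simply connected, locally finite polygonal complex. Let $C$ be a connected subcomplex whose translates cover the complex, and put $\Sigma=\{s:sC\cap C\neq\emptyset\}$. Then $S$ is presented by the generators $\Sigma$ and all true relations $xy=z$ among them. This is Macbeath's theorem [BH, Theorem I.8.10], applied to a small open neighbourhood of $C$.

## 2. The groups

Fix $f\in\mathcal C_\rho$ acting on $B^{\mathbb Z}$. Put
$$(v_1,\dots,v_6)=(-\rho-3,\,-\rho-2,\,-\rho-1,\ \rho+1,\ \rho+2,\ \rho+4).$$
Note that $\sum v_i=1$. Let $A=\{0,1\}^6\times B$, so that a point of $A^{\mathbb Z}$ has six binary tracks and a $B$-track. Define
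$$F=\sigma^{v_1}\times\dots\times\sigma^{v_6}\times f,\qquad \alpha^{p}=\sigma^aF^b\quad\text{for }p=(a,b)\in\mathbb Z^2 .$$
On track $i$, the map $\alpha^p$ is the shift by $\ell_i(p)=a+v_ib$. In particular the action $\alpha$ is faithful.

Let $Y=A^{\mathbb N}$. For $y\in Y$, the letter $(\alpha^py)_j$ makes sense once $j$ is at least a radius of $\alpha^p$. A *$p$-map* is a homeomorphism $\gamma:U\to V$ between clopen subsets of $Y$ such that, for some $n$,
$$\gamma(y)_j=(\alpha^py)_j\qquad(y\in U,\ j\ge n).\tag{1}$$
Under composition the exponents $p$ add, and under inversion they change sign.

Two $p$-maps that agree at a point agree near it, by continuity of their first finitely many coordinates. The germ of a $p$-map determines $p$. Indeed, $\alpha$ is faithful, and every nonempty open set contains a point in which every word occurs infinitely often.

Let $G(f)$ be the groupoid of germs of all $p$-maps. Let $c=(c_1,c_2):G(f)\to\mathbb Z^2$ be the locally constant homomorphism recording $p$. A germ is determined by its source, its range and its value of $c$, so $G(f)$ is Hausdorff. It is effective because it is a groupoid of germs.

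A *piecewise map* is a homeomorphism between clopen sets that is a finite disjoint union of $p$-maps, with $p$ allowed to vary. Define
$$S(f)=[[G(f)]]=\{\text{piecewise maps from }Y\text{ onto }Y\}.$$

The next lemma is a form of the block structure of reversible automata; compare [Ka, Na].

**Lemma 2.1.** *Let $H$ be an automorphism of any full shift $A^{\mathbb Z}$, and let $R\ge1$ be a radius of $H$ and $H^{-1}$. Let $r\ge3R$ and $T=\sigma^rH$. For a left-infinite word $u$, define $e_u:Y\to Y$ by*
$$e_u(y)=T^{-1}(u.y)|_{[0,\infty)}.$$
*Put $E_2=\{e_u\}$ and $E_1=\{y\mapsto ay:a\in A\}$. Then $T$ induces a map $Y\to Y$ with $Te_u=\mathrm{id}$. The set $E_2$ is finite, the images of its distinct members form a clopen partition of $Y$, and $E_1E_2=E_2E_1$.*

*Proof.* The first assertion holds because $r\ge R$. The letter $e_u(y)_j$ depends only on the restriction of $u.y$ to $W_j=[j-r-R,\,j-r+R]$. Hence $E_2$ is finite. The images cover $Y$ because $T$ is a bijection of $A^{\mathbb Z}$.

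Suppose $e_u(y)=e_{u'}(y')$. Applying $T$ to the corresponding two-sided points shows that $u.y$ and $u'.y'$ agree on $[R-r,\infty)$. Let $z\in Y$. If $j\ge2R$, then $W_j\subseteq[R-r,\infty)$, so $e_u(z)_j=e_{u'}(z)_j$. If $j<2R$, then $W_j\subseteq(-\infty,-1]$, so
$$e_u(z)_j=e_u(y)_j=e_{u'}(y')_j=e_{u'}(z)_j.$$
Thus $e_u=e_{u'}$. The images form a finite partition into compact sets, so they are clopen.

Let $e'_u$ be the maps obtained from $r+1$. Then $e'_{ua}(y)=e_u(ay)$. Also $e'_u(y)=a'e_u(y)$, where $a'=T^{-1}(u.y)_{-1}$ depends only on $u$. Hence $E_2E_1\subseteq E_1E_2$. In both families the images partition $Y$, so the families are equal. ∎

Every point of $Y$ has $|E_2|$ preimages under $T$. So $\delta(H)=|E_2|/|A|^r$ is independent of $r$, and is multiplicative under composition and direct products. It equals $1$ on involutions and $2$ on the binary shift. Therefore $\delta(F)=2^{\sum v_i}\delta(f)=2$.

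From now on take $H=F$ and $T=\sigma^rF$. Then
$$n_1:=|E_1|=|A|,\qquad n_2:=|E_2|=2|A|^r.\tag{2}$$
For $m\in\mathbb N^2$ put $\Lambda^m=E_1^{m_1}E_2^{m_2}$, and let $\Lambda=\bigcup_m\Lambda^m$, a monoid of maps $Y\to Y$.

**Lemma 2.2.** *$\Lambda$ is a one-vertex 2-graph. Every element of $G(f)$ is a germ of some $\mu\nu^{-1}$ with $\mu,\nu\in\Lambda$, and $G(f)\cong G_\Lambda$.*

*Proof.* Put $\iota(m)=m_1(1,0)+m_2(r,1)$. This defines an automorphism of $\mathbb Z^2$. Elements of $\Lambda^m$ are $(-\iota(m))$-maps, so their degree $d(\lambda)=m$ is well defined. By Lemma 2.1, $\Lambda^{m+m'}=\Lambda^m\Lambda^{m'}$, and the images of the members of $\Lambda^m$ partition $Y$. In a factorisation $\lambda=\mu\nu$ with $d(\mu)=m$, the inclusion $\lambda Y\subseteq\mu Y$ determines $\mu$, and injectivity then determines $\nu$. So $\Lambda$ is a 2-graph.

Send $y$ to the family $(\lambda_m)$ with $\lambda_m\in\Lambda^m$ and $y\in\lambda_mY$. The sets $\lambda Y$ are compact open and include all cylinders, so this identifies $Y$ with the infinite path space of $\Lambda$.

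Let $\gamma$ be a $p$-map defined at $y$. Write $p=\iota(m)-\iota(m')$ with $m,m'\in\mathbb N^2$. After adding a large multiple of $(1,0)$ to both, (1) gives
$$\sigma^{m_1}T^{m_2}y=\sigma^{m'_1}T^{m'_2}\gamma(y)=:z.$$
Thus $y=\nu z$ and $\gamma(y)=\mu z$ for some $\nu\in\Lambda^m$ and $\mu\in\Lambda^{m'}$. The $p$-maps $\gamma$ and $\mu\nu^{-1}$ agree at $y$, hence near $y$. Sending this germ to $(\mu z,d(\mu)-d(\nu),\nu z)$ is an isomorphism onto $G_\Lambda$ that matches the basic open sets. ∎

**Proposition 2.3.** *Any two nonempty clopen subsets of $Y$ are related by a piecewise map. The group $S(f)$ is infinite, simple, integrally acyclic and of type $F_\infty$.*

*Proof.* Write $kY$ for a disjoint union of $k$ copies of $Y$, and $\simeq$ for equivalence by piecewise maps. By (2), $Y\simeq|A|^rY$ and $Y\simeq2|A|^rY$. Hence $2Y\simeq Y$, and so $kY\simeq Y$ for every $k\ge1$. Every nonempty clopen set is a finite disjoint union of cylinders, each equivalent to $Y$. This proves the first assertion.

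It follows that $G(f)$ is minimal and purely infinite, and that $S(f)$ is infinite. By (2), $n_2-1\equiv1\pmod{n_1-1}$. Now (R2) and (R3) give acyclicity and perfectness, (R1) gives simplicity, and (R4) gives type $F_\infty$. ∎

## 3. Computing a presentation

We need to compute a finite presentation, and (R4) only asserts that one exists. We use an effective version of Brown's method [Br].

**Proposition 3.1.** *A finite presentation of $S=S(f)$ can be computed from $\rho$ and $f$.*

*Proof.* A *chart* is a piecewise map from $Y$ onto a clopen subset of $Y$. We define a polygonal complex $X$.

A *vertex* is a finite set $v$ of charts whose images partition $Y$. Its *height* is $|v|$. *Expanding* $\phi\in v$ in colour $i$ replaces $\phi$ by the set $\phi E_i$. Each expansion gives an ascending *edge*. Write $v\le w$ if there is an ascending path from $v$ to $w$. Fix orders on $E_1$ and $E_2$. There are two kinds of *2-cell* with lowest vertex $v$.

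* A *square* compares the two orders of performing expansions at two distinct charts of $v$.
* A *polygon* compares two ways of replacing one chart $\phi$ by $\phi\Lambda^{(1,1)}$. One side expands $\phi$ in colour 1 and then expands all resulting charts, in order, in colour 2. The other side interchanges the colours.

A descending edge at $v$, called a *merge*, corresponds to an injection $t:E_i\to v$. The merged chart $\phi$ is defined by $\phi e=t(e)$ for $e\in E_i$. In particular $X$ is locally finite.

The group $S$ acts on $X$ by postcomposition. The elements of $S$ taking $v$ to $w$ correspond exactly to the bijections $v\to w$. So $S$ is transitive on the vertices of each height. Every positive height occurs, by Proposition 2.3.

**Step 1: $X$ is connected and simply connected.** By Lemma 2.2 and compactness, every chart $\phi$ satisfies $\phi\Lambda^m\subseteq\Lambda$ for large $m$. Expanding further, every vertex is $\le\Lambda^m$ for all large $m$. Thus finitely many vertices always have a common upper bound. It suffices to show that any two ascending paths from $v$ to $w$ are homotopic.

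Call $P\subseteq\Lambda$ a *tree set* if $\{\mathrm{id}\}\le P$. We first prove:

$(*)$ If all members of a tree set $P$ have positive second degree, then $E_2\le P$.

Induct on $|P|$. We have $P\ne\{\mathrm{id}\}$. If $P$ can be reached by first expanding in colour 2, we are done. Otherwise $P=\bigsqcup_{e\in E_1}eP_e$ for smaller tree sets $P_e$, and each $P_e\ge E_2$ by induction. Then $P\ge E_1E_2=E_2E_1\ge E_2$. This proves $(*)$.

Applying $(*)$ to the sets $P_e$ also shows that a tree set above both $E_1$ and $E_2$ is above $\Lambda^{(1,1)}$.

If $v\le w$, then $w=\bigsqcup_{\phi\in v}\phi P_\phi$ for uniquely determined tree sets $P_\phi$. Suppose two ascending paths from $v$ to $w$ start with different edges. These edges begin the two sides of a square or polygon, and its top vertex is $\le w$. For a square this holds because the two expansions concern different sets $P_\phi$. For a polygon it is the preceding observation. Induction on $|w|-|v|$, applied at the second vertices of the two paths, now shows that the paths are homotopic.

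**Step 2: an explicit height bound.** Let $X_n$ be the subcomplex of cells whose vertices have height at most $n$. Put $N=5n_1n_2$. We claim that $X_N$ is connected and simply connected.

Each cell has a unique highest vertex. Thus $X_n$ is obtained from $X_{n-1}$ by attaching, for each $v$ of height $n$, the cone on a graph $L_v$. The vertices of $L_v$ are the merges at $v$, and its edges are the 2-cells with top $v$. The attaching map $j_v:L_v\to X_{n-1}$ sends a merge to its lower endpoint. It sends a 2-cell to its boundary with the two edges at $v$ removed.

The *support* of a vertex or edge of $L_v$ is the set of charts of $v$ being merged. It has at most $n_1n_2$ elements. Merges with disjoint supports are joined by a square edge.

Let $\varepsilon$ be an edge of $L_v$, and let $t$ be a merge whose support is disjoint from that of $\varepsilon$. They span a triangle in $L_v$, which we call *good*. The merge $t$ can be performed at every vertex of the cell $\varepsilon$. This gives a parallel copy of that cell, joined to it by squares, and together these form the surface of a prism. The faces not containing $v$ form a disc in $X_{n-1}$ bounded by the image of the triangle. So $j_v$ sends good triangles to null-homotopic loops.

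Let $n>N$. Then any four supports are avoided by some merge, so $L_v$ is connected. Every loop in $L_v$ contracts across good triangles, as follows. First replace each polygon edge by two square edges. Next, replace a path of three square edges by a path of two, through a merge disjoint from its four vertices. Repeat until the loop has length at most three, and cone it off in the same way.

Hence $j_v$ is trivial on $\pi_1$. By van Kampen's theorem, $X_{n-1}\subseteq X_n$ induces isomorphisms on $\pi_0$ and $\pi_1$ for $n>N$. The claim follows from Step 1.

**Step 3: the algorithm.** From the local rule of $F$ we find that of $F^{-1}$ by search. We then compute $E_2$ and the commutation rules $E_1E_2=E_2E_1$. Store a chart $\phi$ as a finite table $\lambda\mapsto\phi\lambda\in\Lambda$, for $\lambda\in\Lambda^m$. By refining tables we can compose charts, test equality, and list the cells at a vertex.

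Search $X_N$ breadth-first from $\{\mathrm{id}\}$ until a vertex of each height $1,\dots,N$ has been reached. Let $C$ be the union of all closed cells of $X_N$ containing a visited vertex. It is finite and connected, and its translates cover $X_N$.

The set $\Sigma=\{s:sC\cap C\ne\emptyset\}$ is found by listing the bijections between vertices of $C$. Test every equation $xy=z$ in $\Sigma$. By (R5), the result is a finite presentation of $S$. ∎

## 4. Rigidity

We now prove the second assertion of Theorem B. Primes denote objects built from $f'$. The groupoid $G(f)$ does not depend on $r$, so we use the same $r$ for $f$ and $f'$.

### Conjugate automata give isomorphic groups

Suppose $f\sim f'$. Counting shift-fixed points gives $|B|=|B'|$, so we may assume $A=A'$. There is then an automorphism $\Theta$ with $\Theta F=F'\Theta$.

Apply Lemma 2.1 to $\Theta$, and choose one of the resulting inverse branches $e:Y\to eY$. Beyond a fixed coordinate, $e$ and $e^{-1}$ are given by $\Theta^{-1}$ and $\Theta$, composed with powers of $\sigma$. Hence conjugation by $e$ identifies the $p$-maps for $f'$ with the $p$-maps for $f$ between subsets of $eY$. Composing $e$ with a piecewise map $eY\to Y$ from Proposition 2.3 conjugates $S(f')$ onto $S(f)$.

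### Local dynamics

A germ fixing $y$ is *stable* if a representative maps arbitrarily small neighbourhoods of $y$ into themselves.

**Lemma 4.1.** *Let $\gamma$ be a $p$-map fixing $y$, where $p=(a,b)\ne0$.*

1. *If some $\ell_i(p)=0$, then $y$ is a non-isolated fixed point of $\gamma$.*
2. *If every $\ell_i(p)\ne0$ and $|a|>\rho|b|$, then $y$ is an isolated fixed point.*
3. *If $\gamma$ is stable at $y$, then every $\ell_i(p)\le0$.*
4. *If $a<0=b$, then $\gamma$ is stable at $y$.*

*Proof.* Let $n$ be as in (1).

(1) Change $y$ far out on track $i$. By (1) and continuity of the first $n$ coordinates of $\gamma$, the new point is still fixed.

(2) For each $k\in\mathbb Z$ there is $j_k$ such that every fixed point $z$ of $\gamma$ satisfies $z_j=(\alpha^{kp}z)_j$ for $j\ge j_k$. For track $i$, choose $k$ with $k\ell_i(p)<0$. For the $B$-track, choose $k$ with $ka+\rho|kb|+R_0<0$. These equations express every sufficiently late letter of $z$ in terms of earlier letters. So $\gamma$ has only finitely many fixed points.

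(3) Suppose $\ell=\ell_i(p)>0$. Let $U$ be a neighbourhood of $y$ with $\gamma U\subseteq U$, so small that its points agree with $y$ on $[0,n+\ell)$. Let $j$ be the least position at which some $z\in U$ differs from $y$ on track $i$. Then $\gamma(z)\in U$ differs from $y$ on that track at $j-\ell$, a contradiction.

(4) By (1) and continuity, $\gamma$ maps every sufficiently small cylinder around $y$ into itself. ∎

Let $\operatorname{Per}(y)\le\mathbb Z^2$ be the image under $c$ of the isotropy group at $y$. The map $c$ is injective on that group. If $y$ is $\sigma$-periodic, then $\operatorname{Per}(y)$ has rank two, because $F$ permutes the finitely many points of each period.

The *slope* of $p=(a,b)\ne0$ is $t(p)=-a/b\in\mathbb P^1(\mathbb R)$. Thus $\ell_i(p)=0$ exactly when $t(p)=v_i$. Let $\mathcal D(y)$ be the set of slopes of those nonzero $p\in\operatorname{Per}(y)$ whose germ has $y$ as a non-isolated fixed point. When $\operatorname{Per}(y)$ has rank two, Lemma 4.1 gives
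$$\{v_1,\dots,v_6\}\subseteq\mathcal D(y)\subseteq\{v_1,\dots,v_6\}\cup[-\rho,\rho].\tag{3}$$

We also need a cocycle lemma of Livšic type.

**Lemma 4.2.** *Let $\omega:G(f)\to\mathbb Z$ be a locally constant homomorphism. Suppose it vanishes on the germ of $\sigma^n$ at $y$ whenever $\sigma^ny=y$. Then there are $\kappa\in\mathbb Z$ and a locally constant $\eta:Y\to\mathbb Z$ such that, for every germ $\gamma$ from $y$ to $z$,*
$$\omega(\gamma)=\kappa c_2(\gamma)+\eta(z)-\eta(y).$$

*Proof.* Let $\xi(y)$ be the value of $\omega$ on the germ of $\sigma$ at $y$. It depends only on the first $k+1$ letters of $y$, for some $k$. So $\xi$ is an edge weight on the de Bruijn graph with vertex set $A^k$. This graph is strongly connected, and by hypothesis every directed closed walk has weight zero. Hence $\xi=\eta\circ\sigma-\eta$ for a function $\eta$ of the first $k$ letters.

Subtract this coboundary, so that $\omega$ vanishes on all germs of $\sigma$. Let $\zeta(y)$ be its value on the germ of $T$ at $y$. Since $\sigma T=T\sigma$, we have $\zeta\circ\sigma=\zeta$. Thus the continuous function $\zeta$ is a constant $\kappa$. By Lemma 2.2, the germs of $\sigma$ and $T$ generate $G(f)$, and $c_2$ takes the values $0$ and $1$ on them. ∎

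### Isomorphic groups give conjugate automata

Suppose $S(f)\cong S(f')$. By (R1), $G(f)\cong G(f')$. Since these are groupoids of germs, the isomorphism is conjugation by a homeomorphism $h:Y\to Y'$. Put
$$\omega(\gamma)=(\omega_1(\gamma),\omega_2(\gamma))=c'(h\gamma h^{-1}).$$

**Step 1: periods are multiplied by a positive scalar.** Suppose $\operatorname{Per}(y)$ has rank two. The induced isomorphism $\operatorname{Per}(y)\to\operatorname{Per}(hy)$ extends to some $M_y\in GL_2(\mathbb Q)$. Let $\mu$ be the projective transformation by which $M_y$ acts on slopes. Isolation of fixed points is a topological property, so $\mu\mathcal D(y)=\mathcal D(hy)$.

Choose $n>0$ with $(-n,0)\in\operatorname{Per}(y)$. Its germ is stable, and stability is also topological. By Lemma 4.1,
$$\ell_i\bigl(M_y(-n,0)\bigr)\le0\quad\text{for all }i.\tag{4}$$
On a vector with slope in $(v_1,v_6)$, the forms $\ell_1$ and $\ell_6$ are nonzero with opposite signs. So $\mu(\infty)\notin(v_1,v_6)$. Also $\mu(\infty)\notin\mathcal D(hy)$, because $\infty\notin\mathcal D(y)$. Hence $\mu(\infty)$ lies in the open arc $J=\mathbb P^1(\mathbb R)\setminus[v_1,v_6]$.

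By (3), $J$ is a connected component of the complement of $\mathcal D(y)$, and also of the complement of $\mathcal D(hy)$. Therefore $\mu J=J$, and $\mu$ restricts to a monotone bijection of $[v_1,v_6]$.

In both $\mathcal D(y)$ and $\mathcal D(hy)$, the three smallest elements are $v_1,v_2,v_3$ and the three largest are $v_4,v_5,v_6$. If $\mu$ were decreasing, it would send each $v_i$ to $v_{7-i}$. It would then agree with $t\mapsto-t$ at $v_2,v_3,v_4$, and hence everywhere. This is impossible because $v_6\ne-v_1$.

So $\mu$ is increasing, fixes $v_1,v_2,v_3$, and is the identity. Thus $M_y=\kappa_yI$, and $\kappa_y>0$ by (4).

**Step 2: the cocycle is preserved up to a coboundary.** By Step 1, Lemma 4.2 applies to $\omega_2$. Coboundaries vanish on isotropy, so all the $\kappa_y$ equal one positive integer $\kappa$. The same argument for $h^{-1}$ shows that $1/\kappa$ is an integer. Hence $\kappa=1$.

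Now Lemma 4.2 applies to $\omega_1-c_1$. This cocycle vanishes on rank-two isotropy groups, so its coefficient of $c_2$ is zero. Altogether there is a locally constant $\eta:Y\to\mathbb Z^2$ with
$$\omega(\gamma)=c(\gamma)+\eta(z)-\eta(y)\quad\text{for every germ $\gamma$ from $y$ to $z$}.\tag{5}$$

**Step 3: a two-sided conjugacy.** This step adapts the argument of [CR, §6]. Let $Q$ be $\sigma$ or $T$, with exponent $q=(1,0)$ or $(r,1)$ respectively. Let $Q'$ be its counterpart on $Y'$. By (5) and compactness, there is $n$ such that
$$h(Qy)_j=\bigl(\alpha'^{\,q+\eta(Qy)-\eta(y)}h(y)\bigr)_j\qquad(y\in Y,\ j\ge n).$$
The function $\eta$ is bounded. So, for large $N$, the formula
$$k(y)_j=\bigl(\alpha'^{-\eta(y)}h(y)\bigr)_{j+N}$$
defines a continuous map $k:Y\to Y'$ with $kQ=Q'k$ for both choices of $Q$. It is a sliding block code. Its two-sided extension $\Theta:A^{\mathbb Z}\to A'^{\mathbb Z}$ intertwines $\alpha$ and $\alpha'$.

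Equation (5) holds for $h^{-1}$ with the function $-\eta\circ h^{-1}$. Taking $N$ large enough for both constructions, we obtain $k'$ and $\Theta'$ in the opposite direction. Write $\doteq$ for agreement in all sufficiently large coordinates. Since $\Theta'$ is a block code intertwining the actions,
$$k'k(y)\doteq\sigma^N\alpha^{-\eta(y)}k'(hy)\doteq\sigma^{2N}y .$$
Taking $y$ to contain every word infinitely often gives $\Theta'\Theta=\sigma^{2N}$. Symmetrically, $\Theta\Theta'=\sigma^{2N}$. Thus $\Theta$ is a conjugacy from $F$ to $F'$.

**Step 4: removing the binary tracks.** Suppose $x,\tilde x\in A^{\mathbb Z}$ differ only in finitely many letters of the $B$-track. Put $p_i=(-v_i,1)$. Because $|v_i|>\rho$, the points $\alpha^{np_i}x$ and $\alpha^{np_i}\tilde x$ agree on any given finite window for all large $n$. By uniform continuity, so do $\alpha'^{np_i}\Theta x$ and $\alpha'^{np_i}\Theta\tilde x$. But $\alpha'^{p_i}$ is the identity on track $i$. So $\Theta x$ and $\Theta\tilde x$ agree on track $i$, for each $i$.

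By continuity, the binary tracks of $\Theta x$ depend only on the binary tracks of $x$. The same holds for $\Theta^{-1}$. Hence $\Theta$ maps $\{0\}\times B^{\mathbb Z}$ onto a set $\{u\}\times B'^{\mathbb Z}$. The first set is $\alpha$-invariant, so the second is $\alpha'$-invariant. The actions on these sets are given by $(\sigma,f)$ and $(\sigma,f')$. Therefore $f\sim f'$.

Together with Propositions 2.3 and 3.1, this proves Theorem B. ∎

## 5. Proof of Theorem C

Let $\Omega=\{0,1\}^{\mathbb N}$. A program enumerating finite binary words defines a closed set $K\subseteq\Omega$, consisting of the sequences with no enumerated prefix.

**Proposition 5.1.** *From such a program one can compute an integer $\rho$ and, uniformly in clopen sets $C\subseteq\Omega$, automorphisms $f_C\in\mathcal C_\rho$ such that:*

* **(a)** *if $C\cap K=C'\cap K$, then $f_C\sim f_{C'}$;*
* **(b)** *if $K\neq\emptyset$, then $f_\emptyset\not\sim f_\Omega$.*

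The construction uses a bit carried by a machine head and a bit stored at the end of its tape, both toggled when the head returns there. This device appears in Salo's work [Sa1, Sa2]. We obtain reversibility by touring a tree of configurations, as in [LMT].

### The machine

Consider a deterministic Turing machine with cells $0,1,2,\dots$. Cell $j$ holds a read-only bit $\chi_j$ and a work symbol, initially blank. The head starts in cell $0$ and moves one cell at every step. By including a parity bit, we arrange that the state changes at every step.

The machine works in rounds. In round $n$ it runs the given program for $n$ steps, and halts if a prefix of $\chi$ has been enumerated. Otherwise it moves its data and its head beyond cell $n$, leaving cells $0,\dots,n$ blank. It then counts its way back to cell $0$ and begins the next round. Thus:

* **(M1)** The machine halts if and only if $\chi\notin K$.
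* **(M2)** If $\chi\in K$, then for every $n$ there is a time when the first $n$ work symbols are blank and the head is to their right.

Let $L$ and $R$ be disjoint copies of the work alphabet, and let $\square\in L$ be the blank. Let $H$ be the set of triples (state, scanned symbol, *flag*), where the flag lies in $\mathbb Z/2$. Encode the visited part of the tape by a word in $W=L^*HR^*$, and write $\circ$ for an unvisited cell.

The steps of the machine are then given by finitely many rules $u\to v$ of the forms
$$h\,r\to l\,h',\qquad l\,h\to h'\,r,\qquad h\circ\circ\ \to\ l\,h'\circ ,\tag{6}$$
where $l\in L$, $r\in R$, and $h\ne h'$ lie in $H$. Each rule preserves the flag and requires a specified read-only bit in the cell occupied by $h$. List the rules with flag $0$ first, followed by the same rules with flag $1$ in the same order. Let $h_0,h_1\in H$ be the initial letters with flags $0,1$.

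### The automorphisms

Let $D$ consist of $L\cup H\cup R\cup\{\circ,\vdash\}$, where $\vdash$ is a new symbol, together with a barred copy of each of these letters except $\square$ and $\vdash$. We define involutive automorphisms of $(\{0,1\}\times D)^{\mathbb Z}$. None of them changes the read-only track or the positions of $\vdash$.

* $\beta$ exchanges each letter with its barred copy, and fixes $\square$ and $\vdash$.
* $s_j$ exchanges the two sides of the $j$th rule, at all occurrences where the read-only bit permits that rule.
* $\tau$ exchanges all occurrences of $\vdash h_0\circ$ and $\vdash h_1\circ$.

In each exchanged pair $\{u,v\}$, no nonempty proper suffix of either word is a prefix of either word. For the rules (6), this follows from $h\ne h'$ and the disjointness of $L,H,R,\{\circ\}$. So occurrences cannot overlap, and an exchange leaves the set of their positions unchanged. Hence these maps are well-defined involutions.

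Let $s$ be the product of the $s_j$ in the listed order, and put $g=\beta s\tau$. Let $\rho\ge1$ be a radius of $g$ and $g^{-1}$.

Write $\chi(x)\in\Omega$ for the read-only track of $x$ on $[0,\infty)$. Put $\varphi_C(x)=1$ if $\chi(x)\in C$ and cells $-1,0,1$ read $\vdash h_0\circ$ or $\vdash h_1\circ$. Otherwise put $\varphi_C(x)=0$. Add a track $z\in(\mathbb Z/2)^{\mathbb Z}$ and define
$$f_C(x,z)=\bigl(gx,\ z+(\varphi_C(\sigma^jx))_{j\in\mathbb Z}\bigr).$$
This is a product of involutions. The power $f_C^n$ adds to $z$ a sum of fixed local functions of points $g^kx$ with $|k|\le|n|$. Hence $f_C\in\mathcal C_\rho$.

### Isolated computations

Let $2\le N\le\infty$. Let $\Gamma(\chi,N)$ be the directed graph whose vertices are the words $w\in W$ with $|w|<N$, and whose edges are the machine steps between them on read-only input $\chi$. Every vertex has at most one outgoing edge. Along edges, the flag is constant and the length does not decrease.

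Let $\Gamma_\epsilon(\chi,N)$ be the connected component of $h_\epsilon$. Suppose the forward path from $h_\epsilon$ ends, at a word $w_*$. Then this component consists of the vertices whose forward path ends at $w_*$. Consequently:

$(**)$ In this case $\Gamma_\epsilon(\chi,N)$ is a finite tree, and all its words have length at most $|w_*|$.

By (M1) and (M2), this applies whenever $\chi\notin K$ or $N<\infty$.

Say that $x$ has *type* $(N,w)$, where $w\in W$ and $|w|<N$, if its $D$-track on $[-1,N)$ reads $\vdash w\,\circ^{N-|w|}$ and, when $N<\infty$, cell $N$ does not hold $\circ$. A point has at most one type.

**Lemma 5.2.** *Let $x$ have type $(N,w)$.*

1. *The point $s_jx$ has type $(N,w')$. Here $w'$ is the other end of the edge of $\Gamma(\chi(x),N)$ at $w$ given by rule $j$, or $w'=w$ if there is no such edge.*
2. *The point $\tau x$ has type $(N,h_{1-\epsilon})$ if $w=h_\epsilon$, and type $(N,w)$ otherwise.*
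3. *The points $\beta s_j\beta x$ and $\beta\tau\beta x$ have type $(N,w)$.*

*Proof.* In an exchanged word, $\vdash$ occurs only as the first letter, the first letter is never $\circ$, and $\circ$ is never followed by a different letter. So an occurrence in $x$ that meets $[-1,N)$ lies inside that interval. An exchange starting at $N$ cannot put $\circ$ there. Parts 1 and 2 now follow from the definitions.

In $\beta x$, the interval $[-1,N)$ has no unbarred head letter. It begins with $\vdash$ and, if finite, ends with a barred letter. Exchanged words are unbarred and contain a head letter, so no occurrence meets this interval. No exchange creates a barred $\circ$ in cell $N$. This proves part 3. ∎

### Proof of Proposition 5.1(a)

The clopen set $\Delta=C\,\triangle\,C'$ is disjoint from $K$. By compactness there is $m$ such that, for every $\chi\in\Delta$, the machine halts after visiting at most $m$ cells.

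Let $Z$ be the set of points $x$ with $\chi(x)\in\Delta$ that have a type $(N,w)$ with
$$w\in\Gamma_0(\chi(x),N)\cup\Gamma_1(\chi(x),N).$$
By $(**)$, all these words have length at most $m$. The components are the same for all $N>m$, and they depend on $\chi$ only through its first $m$ bits. So membership in $Z$ depends on finitely many coordinates, and $Z$ is clopen.

The sets $Z$ and $\beta Z$ are disjoint, since the first letter other than $\square$ in $[0,\infty)$ is unbarred on $Z$ and barred on $\beta Z$. For $x\in Z$ of type $(N,w)$, let $\psi(x)=\psi(\beta x)$ be the flag of $w$. Put $\psi=0$ outside $Z\cup\beta Z$. Then $\psi$ is continuous.

By Lemma 5.2, the set $Z\cup\beta Z$ is invariant under all our involutions. The function $\psi$ is invariant under $\beta$ and every $s_j$, and $\psi\circ\tau+\psi=\varphi_\Delta$. Hence
$$\psi\circ g+\psi=\varphi_C+\varphi_{C'}.$$
The automorphism $(x,z)\mapsto\bigl(x,\ z+(\psi(\sigma^jx))_j\bigr)$ therefore conjugates $f_C$ to $f_{C'}$. ∎

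### Proof of Proposition 5.1(b)

We show that continuous invariant functions separate the fixed points of $f_\emptyset$, but not those of $f_\Omega$. This property is preserved by conjugacy.

Suppose $gx=x$, that is, $s\tau x=\beta x$. Barred letters are unchanged by $s\tau$ and changed by $\beta$, so $x$ has none. Then $\beta x=s\tau x$ has none either. Thus the $D$-track of $x$ contains only $\square$ and $\vdash$.

A fixed point of $f_\emptyset=g\times\mathrm{id}$ is therefore determined by its read-only track, the positions of $\vdash$, and $z$. All of these are continuous invariants of $f_\emptyset$. This proves the first claim.

Now choose $\chi\in K$, and extend it by zeros to the left. Given $n$, use (M2) to choose a word $w$ on the run from $h_0$ that begins with $\square^n$. Put $N=|w|+1$. Let $x_n$ have read-only track $\chi$ and $D$-track
$$\cdots\square\square\vdash w\circ\square\square\cdots,$$
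with $\vdash$ in cell $-1$. Let $x_n'$ be the same point with the flag changed. Along the $g$-orbit of $x_n$, nothing changes outside $[0,N)$. Since $g^2=(\beta s\tau\beta)(s\tau)$, Lemma 5.2 shows that $g^2$ acts on types as $s\tau$.

On the finite tree $\Gamma_0(\chi,N)$, the permutation $s$ is a product containing the transposition of each edge exactly once. Such a product is a single cycle through all the vertices, because each successive transposition joins two different cycles. Let $t$ be its length. On $\Gamma_1(\chi,N)$, the map $s$ is the same cycle with the other flag, and $\tau$ only exchanges $h_0$ and $h_1$.

It follows that $g^{2t}x_n=x'_n$. Moreover, $\varphi_\Omega(g^kx_n)=1$ for exactly one $k\in[0,2t)$: it happens once at an even time, and the head letter is barred at odd times. There is only one $\vdash$, so
$$f_\Omega^{2t}(x_n,0)=(x'_n,\mathbf 1_{\{0\}}).$$

As $n\to\infty$, both $x_n$ and $x'_n$ tend to the point $x_*$ with read-only track $\chi$ and $D$-track $\cdots\square\vdash\square\cdots$. Every continuous $f_\Omega$-invariant function therefore agrees on the two distinct fixed points $(x_*,0)$ and $(x_*,\mathbf 1_{\{0\}})$. ∎

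### Encoding an equivalence relation

We finish with a recursion-theorem argument of a kind familiar from the study of c.e. equivalence relations [BS].

Conjugacy of automorphisms is c.e., since one can search through the local rules of a conjugacy and its inverse. Let $\approx_k$ be the equivalence relation generated by the first $k$ enumerated pairs of $\approx$. Put $C_n=\{\chi\in\Omega:\chi_n=1\}$.

The construction in Proposition 5.1 uses only the text of the program defining $K$. So, by Kleene's recursion theorem, we may write a program that has access to its own associated automorphisms $f_n:=f_{C_n}$. At stage $k$, the program performs $k$ steps of the enumeration of pairs $(m,n)$ with $f_m\sim f_n$. It then acts as follows.

* If some pair found satisfies $m\not\approx_k n$, it chooses one such pair, excludes from $K$ all sequences with $\chi_m=1$ or $\chi_n=0$, and stops.
* Otherwise it excludes all sequences that are not constant on $\approx_k$-classes, and goes to the next stage.

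Each excluded set is clopen, so it is described by finitely many prefixes.

Suppose the first case occurs, at stage $k$. Then $K$ contains the indicator function of the $\approx_k$-class of $n$, so $K\neq\emptyset$. Also $C_m\cap K=\emptyset$ and $C_n\cap K=K$. By Proposition 5.1(a),
$$f_\emptyset\sim f_m\sim f_n\sim f_\Omega,$$
contradicting Proposition 5.1(b).

So the first case never occurs, and $f_m\sim f_n$ implies $m\approx n$. It also follows that $K$ is exactly the set of sequences constant on $\approx$-classes. Hence $m\approx n$ implies $C_m\cap K=C_n\cap K$, and then $f_m\sim f_n$ by Proposition 5.1(a). This proves Theorem C. ∎

Setting $S_n=S(f_n)$ and applying Theorem B proves Theorem A. ∎
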